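\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Data}{Data}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\SPSP}{\Sigma^{[k]}\Pi^{[d]}\Sigma\Pi^{[\delta]}}

\title{Polynomial-time reconstruction of depth-4 circuits\\ with bounded top and bottom fan-in}
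\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time reconstruction algorithm, over the rationals, for depth-$4$ circuits of constant top fan-in $k$ and constant bottom fan-in $\delta$. Specifically, given black-box access to
\[
f=\sum_{i=1}^k\prod_j q_{ij},\qquad \deg q_{ij}\le\delta,
\]
the algorithm outputs a generalized circuit for $f$ with at most $k$ product gates. If every two gates differ in factors that span a space of large enough constant dimension, then it recovers the gates themselves.

The result is new already for depth-$3$ circuits ($\delta=1$). There, polynomial time was known only for $k\le 2$ (Sinha), and the best algorithm for general $k$ (Saraf, Shringi and Varadarajan) takes quasi-polynomial time. The main tool is a robust Sylvester-Gallai theorem, which we prove by the absorption method of Peleg and Shpilka.
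\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we show that a sum of constantly many products of low degree polynomials can be learned from its evaluations in polynomial time. A $\SPSP$ circuit is an expression $f=T_1+\dots+T_k$ in which each $T_i$ has degree at most $d$ and is a product of polynomials of degree at most $\delta$. For $\delta=1$ these are the depth-$3$ circuits of top fan-in $k$. In the \emph{reconstruction problem} one may evaluate $f$ at chosen points, and has to find a small circuit for it. We study the worst case, with $k$ and $\delta$ constant.

We first review what is known about this problem, and then the Sylvester-Gallai type theorems from which our solution comes.

\paragraph{Reconstruction of small depth circuits:}
The case $k=1$ is black-box factorization \cite{KT90}. For $\delta=1$, Shpilka \cite{Shp09} treated $k=2$, and Karnin and Shpilka \cite{KS09} every constant $k$, in quasi-polynomial time over small finite fields. In characteristic zero, Sinha \cite{Sin16} gave a polynomial-time algorithm for $k=2$. Saraf and Shringi \cite{SS25} obtained quasi-polynomial time for $k=3$, and this was then extended to all $k$.

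\begin{theorem}[\cite{SSV25}]\label{thm:ssv}
For every constant $k$, depth-$3$ circuits of top fan-in $k$ over $\mathbb R$, $\CC$ or a finite field of large characteristic can be reconstructed, as generalized depth-$3$ circuits of top fan-in $k$, in randomized quasi-polynomial time.
\end{theorem}

In a \emph{generalized} circuit \cite{KS09}, each product gate may have one extra factor that is an arbitrary polynomial in a few linear functions. At depth $4$ there are algorithms for multilinear circuits \cite{GKL12,BSV20} and for sums of powers \cite{GKS20,KST26}. We know of no earlier worst-case subexponential algorithm for $\SPSP$ circuits with $\delta\ge2$, even when $k=2$.

\paragraph{Sylvester-Gallai type theorems:}
The robust Sylvester-Gallai theorem \cite{BDWY13,DSW14} bounds the dimension of a point set in which each point is collinear with a third point for a constant fraction of its partners. Peleg and Shpilka \cite{PS22}, and independently Garg, Oliveira and Sengupta \cite{GOS22}, extended it to quadratic polynomials. The proof in \cite{PS22} grows a small space $V$. Its key point is a uniqueness property: a polynomial outside $\CC[V]$ forms distinct third polynomials with its different neighbors inside $\CC[V]$. So if it has many such neighbors, then adding its variables to $V$ absorbs a constant fraction of the configuration. This can happen only a bounded number of times.

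Nonlinear theorems of this kind were developed for identity testing \cite{OS24,GOS25,GOSSS26}. We apply the method to reconstruction.

\paragraph{Our results:}

\begin{theorem}\label{thm:main}
For all $k,\delta$ there are constants $r,R$ and a randomized algorithm with the following guarantee. It is given $n,d,L$ and black-box access to $f=T_1+\dots+T_k\in\QQ[x_1,\dots,x_n]$, a $\SPSP$ circuit over $\QQ$ with coefficients of bit length at most $L$. In time $(ndL)^{O_{k,\delta}(1)}$, and with probability at least $2/3$, it outputs a representation
\[
f=\sum_{i=1}^{j}G_i\cdot H_i(v_{i1},\dots,v_{ir}),\qquad j\le k.
\]
Here $G_i$ is an explicit product of rational polynomials of degree at most $\delta$, the $v_{il}$ have degree at most $\delta$, and $\deg G_i,\deg H_i\le d$. The coefficients of $H_i$ and $v_{il}$ lie in a number field of polynomial degree, and in $\QQ$ if $\delta=1$.

Furthermore, suppose that the $T_i$ are nonzero, and that for all $i\ne l$ the irreducible factors of $T_iT_l/\gcd(T_i,T_l)^2$ span a space of dimension more than $R$. Then the output is the circuit $T_1+\dots+T_k$ itself.
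\end{theorem}

\begin{remark}
For circuits with rational coefficients, the case $\delta=1$ improves Theorem~\ref{thm:ssv} to polynomial time, with the same kind of output. For every $\delta$, expanding the $H_i$ into monomials gives an ordinary depth-$4$ circuit of polynomial size and bottom fan-in $\delta$.
\end{remark}

\subsection{Proof idea}

As in \cite{KS09}, we merge similar gates until every two are far apart. As in \cite{KS09,Sin16,SSV25}, we restrict to constantly many variables, learn gates modulo factors of other gates, and glue the results.

Let $a$ be an irreducible factor whose multiplicity is not the same in all gates. On the hypersurface $a=0$ fewer than $k$ gates survive, so we can learn them recursively. We do not know $a$, but it has constantly many coefficients, and we run the recursion with these as symbolic parameters.

The difficulty is the gluing. To read the exponent of a factor $q$ from the restriction to $a=0$, we need a component of $q=a=0$ on which no third factor of unknown exponent vanishes. Constantly many restrictions may not determine a gate, and guessing $\log d$ of them costs quasi-polynomial time. We therefore let all the restrictions vote on every exponent and repeat the vote, in the manner of expander decoding \cite{SS96}. Suppose that the current exponents are wrong on a set $E$. The next vote can fail at $q$ only if, for many $a$, a third polynomial from $E$ vanishes on a component of $q=a=0$. This is a robust Sylvester-Gallai condition. Theorem~\ref{thm:sg} shows that, outside one fixed algebra with boundedly many generators, at most $|E|/4$ polynomials $q$ satisfy it. So the errors decay geometrically.

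The proof of Theorem~\ref{thm:sg} follows the plan of \cite{PS22}. We absorb for as long as possible, use uniqueness of the third polynomial for the absorbed neighbors, and use a linear argument for the other neighbors. In place of the linear forms of a quadratic we use the span of the gradients of a polynomial along a generic surface. In place of the structure theorem for quadratics we use Lemma~\ref{lem:normal}. The linear argument is Barthe's scaling \cite{Bar98}, as applied to subspaces by Dvir and Hu \cite{DH16}; a related linearization of incidences appears in \cite{DGOS18}. To keep unique factorization after restricting, we use the small subalgebras of \cite{AH20}, following \cite{OS24,GOS25}.

\subsection{Discussion}

Our exponent depends on the bounds of \cite{AH20} and is very large. Characteristic zero is used in Lemmas~\ref{lem:normal} and~\ref{lem:scaling}, so Theorem~\ref{thm:main} says nothing about the finite field case of Theorem~\ref{thm:ssv}. Like \cite{KS09,SSV25}, we do not separate gates that are close to each other. Doing so would require proper learning in constantly many variables, which we leave open.

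\section{Preliminaries}

\subsection{Notation and basic facts}

We fix $\delta$ and call a polynomial \emph{small} if its degree is at most $\delta$. A quantity is \emph{bounded} if it is at most a function of $\delta$ and of the constants in the statement at hand. Such bounds never depend on $n$, on $d$ or on the number of factors.

\begin{definition}
A tuple $y$ of nonconstant small forms in $\CC[x]=\CC[x_1,\dots,x_n]$ is \emph{regular} if it is a regular sequence and $\CC[x]/\langle y\rangle$ is nonsingular in codimension at most $3$. A \emph{$b$-fiber} is a variety $X=\{y=c\}$, where $y$ is regular, $|y|\le b$ and $c\in\CC^{|y|}$. In particular, $\CC^n$ is a $0$-fiber.
\end{definition}

\begin{theorem}[Theorem B of \cite{AH20}, applied to homogeneous parts]\label{thm:AH}
Any $r$ small polynomials lie in $\CC[y]$ for a regular tuple $y$ whose length is bounded in terms of $r$ and $\delta$.
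\end{theorem}

The degree of an element of $\CC[X]$ is the least degree of a polynomial representing it.

\begin{fact}\label{fact:fiber}
Let $y$ be regular and $X=\{y=c\}$.
\begin{enumerate}
\item $\CC[x]$ has a homogeneous basis $m_0=1,m_1,\dots$ over $\CC[y]$. It restricts to a $\CC$-basis of $\CC[X]$.
\item $\CC[X]=\CC[x]/\langle y-c\rangle$ is a unique factorization domain in which degrees add. In particular, its units are constants and factors of small elements are small.
\item The zero set $Z(q)\subset X$ of a prime $q\in\CC[X]$ has degree $\deg q\cdot\deg X$.
\end{enumerate}
\end{fact}

Indeed, freeness holds for every regular sequence of forms. The associated graded ring of $\CC[x]/\langle y-c\rangle$ is the normal domain $\CC[x]/\langle y\rangle$, so degrees add, and item 3 follows by comparing Hilbert functions. The homogenized ring is a complete intersection that is again nonsingular in codimension at most $3$. It is therefore factorial \cite[XI, 3.14]{SGA2}, and so is its dehomogenization.

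Primes are taken up to scalars. We represent each by its monic normal form for a degree-compatible monomial order.

A regular tuple $W$ is \emph{closed} on an irreducible variety $Z$ if the ideal of $Z$ is generated by elements of $\CC[W]$. Then $Z$ is a union of fibers of $W$. We also write $\CC[W]$ for its image in $\CC[Z]$. By Theorem~\ref{thm:AH}, boundedly many small polynomials on a $b$-fiber lie in $\CC[W]$ for some bounded closed $W$.

\begin{claim}\label{cla:closed}
Let $W$ be closed on $Z$. A rational function on $Z$ that is constant on a Zariski dense set of fibers of $W$ lies in $\CC(W)$. If $g\in\CC[Z]$ is algebraic over $\CC(W)$, or divides a nonzero element of $\CC[W]$, then $g=H(W)$ for a polynomial $H$ with $\deg H\le\deg g$.
\end{claim}

\begin{proof}
Write the function as $\sum P_j(W)m_j/\sum Q_j(W)m_j$. The vectors $(P_j)$ and $(Q_j)$ are proportional on a dense subset of $W(Z)$, hence on all of it. So the function equals some $P_j(W)/Q_j(W)$.

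In both cases $g$ is constant on a general fiber, as fibers are irreducible and have only constant units. Expand a representative of least degree as $\sum H_j(W)m_j$. Then $H_j$ vanishes on $W(Z)$ for $j\neq0$, and we take $H=H_0$.
\end{proof}

Consequently, on a $b$-fiber, all primes occurring in an element of $\CC(W)$ lie in $\CC[W]$. Also, a set of small polynomials of bounded transcendence degree lies in $\CC[W]$ for a bounded closed $W$. We use both facts freely.

\subsection{Gates and rank}

\begin{definition}
For a rational function $u$ on an irreducible variety, $\rank(u)$ is the least $r$ such that $u\in\CC(v_1,\dots,v_r)$ for some small $v_1,\dots,v_r$. A \emph{$\rho$-gate} on a $b$-fiber $X$ is a nonzero element $G\cdot H(v_1,\dots,v_\rho)$ of $\CC[X]$, where $G$ is a product of small polynomials, $H$ is a polynomial, and the \emph{arguments} $v_l$ are small. Two gates $C,C'$ are \emph{$R$-far} if $\rank(C/C')>R$.
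\end{definition}

If $W$ is closed and $\CC[W]$ contains the arguments of a gate, then the gate is an element of $\CC[W]$ times a product of small primes outside $\CC[W]$. Note also that $\rank(u)\le n$. Thus a function of large rank on a $b$-fiber $X$ forces $\dim X$ to be large.

\begin{claim}\label{cla:merge}
If $\rho$-gates $C,C'$ on a $b$-fiber are not $R$-far, then $C+C'$ is either zero or a gate with boundedly many arguments that is not $R$-far from $C$ or from $C'$.
\end{claim}

\begin{proof}
Take a bounded closed $W$ such that $\CC[W]$ contains all the arguments and $C/C'\in\CC(W)$. The two gates have the same factors outside $\CC[W]$. So $C=Gh$ and $C'=Gh'$ with $h,h'\in\CC[W]$, and $C+C'=G(h+h')$. Finally, $(C+C')/C=1+C'/C$, and symmetrically.
\end{proof}

\subsection{Restriction mapping}

Let $X=\{y=c\}$ be a $b$-fiber and $a$ a small prime. For $u\in\CC(X)^\times$, let $u|_a$ be the restriction of $u/a^{\ord_a u}$ to $Z(a)$. This map is multiplicative. If $V$ is closed and $0\ne h\in\CC[V]$, then $h|_a\in\CC[V]$ by Claim~\ref{cla:closed}.

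Let $b^+$ be the bound of Theorem~\ref{thm:AH} for $b+1$ polynomials. A \emph{chart} for $a$ is a regular tuple $y'$ of length at most $b^+$ such that $\CC[y']$ contains $y$ and $a$. It partitions $Z(a)$ into $b^+$-fibers. A statement holds on a \emph{general} fiber if it holds over a dense open subset of $y'(Z(a))$.

\begin{claim}\label{cla:chart}
For all $b,\rho$ there is $\rho_1$, and for every $R$ there is then $r$, such that the following holds for all $\rho$-gates $C,C'$ on $X$, all small primes $a$ and all charts for $a$. On a general fiber, $C|_a$ and $C'|_a$ are $\rho_1$-gates. If $\rank((C/C')|_a)>r$, then they are $R$-far there.
\end{claim}

\begin{proof}
Take a bounded closed $V$ with all the arguments in $\CC[V]$. The first statement holds with $\rho_1\ge|V|$. Write $u=(C/C')|_a=(h_1/h_2)\prod q^{e_q}$, with $h_1,h_2\in\CC[V]$ and finitely many small $q$.

Suppose that $u$ has rank at most $R$ on a dense set of fibers of the chart $y'$. On each of these, the primes occurring in $u$ have bounded transcendence degree. A transcendence basis among them consists of factors of $h_1h_2$ and of the members of a bounded set $Q$ of the $q$'s. There are finitely many possible sets $Q$, so one of them serves a dense set of fibers.

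Let $W$ be a bounded regular tuple with $y',V,Q\subset\CC[W]$. It is closed on these fibers and on $Z(a)$. By Claim~\ref{cla:closed}, $u\in\CC(W)$ on each of these fibers. Their union is dense in $Z(a)$ because $y'$ is flat, so the same claim gives $u\in\CC(W)$ on $Z(a)$. Thus $\rank(u)$ is bounded.
\end{proof}

\subsection{Computing with parameters}\label{sec:param}

In constant dimension we can run an algorithm on a whole algebraic family of inputs at once. An \emph{object} is a constructible subset of an affine space of constant dimension. Polynomials, vectors, matrices and indexed collections are objects through their graphs. A \emph{family} is a constructible subset of $\CC^{t}\times\CC^{t'}$, with $t,t'$ constant, given by a quantifier-free formula in dense integer polynomials. Its members are its fibers over the \emph{parameters} in $\CC^t$. Degree bounds are given in unary.

An operation on objects is \emph{uniform} if a polynomial-time algorithm turns any family of inputs into a family of valid outputs over the same parameters. The next lemma is standard elimination theory (compare \cite{Chi17}). We prove it in Appendix~\ref{sec:appendix}.

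\begin{lemma}\label{lem:uniform}
The following operations are uniform.
\begin{enumerate}
\item Applying a fixed first-order formula to given objects.
\item Partitioning an object into irreducible locally closed pieces, indexed by a finite object, and finding their dimensions. This includes counting and quantifying over general points.
\item Polynomial arithmetic, linear algebra, and finding the polynomials of a given degree that vanish on an object. This includes Zariski closure.
\item Multiplying polynomials indexed by a finite object.
\item Updating, polynomially many times, rational labels of polynomial length on the tuples of constant length from a finite object. Here the new label of a tuple is a polynomial-time function of the labels of its subtuples and of the multiset of labels of its extensions.
\end{enumerate}
\end{lemma}

A \emph{procedure} consists of constantly many steps. Each step is a uniform operation, a test that may reject, or a guess of constantly many complex numbers. A guess only adds parameters. Hence, for a family of inputs, the family of all accepting runs and their outputs is computable in polynomial time. In particular, one procedure may quantify over the runs of another, on a whole family of inputs.

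When $n$ is constant, a small polynomial has constantly many coefficients. Being a small prime, a regular tuple or a chart is then a first-order condition. Divisibility in $\CC[X]$, and hence $\ord_a f$ and $f|_a$, reduces to linear algebra.

\section{A robust Sylvester-Gallai theorem for two sets}\label{sec:sg}

Let $X=\{y=c\}$ be a $b$-fiber of dimension at least $3$, and let $\cL$ be a finite set of small primes. Fix a countable algebraically closed field $K\subset\CC$ containing the coefficients of all given polynomials. Let $\Lambda$ be the image of an affine map $\CC^{|y|+2}\to\CC^n$ whose coefficients are algebraically independent over $K$.

By Bertini's theorem, $X\cap\Lambda$ is a reduced irreducible surface, and $\Gamma_q=Z(q)\cap\Lambda$ is an irreducible curve for each $q\in\cL$. Put $B=\delta^{b+2}$. Each curve has degree at most $B$, and two of them share at most $B$ points. For a polynomial $g$ let
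\[
U(g)=\spn\{\nabla g(p): p\in X\cap\Lambda\}\subseteq\CC^n,
\]
and for a tuple take the sum of these spaces. If $g$ is small then $\dim U(g)$ is bounded. By the chain rule, $U(H(V))\subseteq U(V)$.

\begin{definition}
Let $\cU\supseteq U(y)$ be a subspace. A point $p\in\Gamma_q$ is \emph{critical} for $q$ if $\nabla q(p)\in\cU$. The prime $q$ is \emph{absorbed} if all points of $\Gamma_q$ are critical for $q$, and is \emph{free} otherwise.
\end{definition}

By B\'ezout's theorem, a free prime has at most $B$ critical points. Suppose now that we are also given $\cA\subseteq\cL$, a tuple $V$ of small polynomials, and such a tuple $V_a$ for every $a\in\cA$.

\begin{definition}
Let $q\in\cL$ be free and $E\subseteq\cL$. A prime $a\in\cA\setminus\{q\}$ is \emph{clean} for $(q,E)$ if $\Gamma_q\cap\Gamma_a$ contains a point that is not critical for $q$, and at every such point $p$:
\begin{itemize}
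\item no prime of $\cL\setminus\{q,a\}$ that is absorbed or belongs to $E$ vanishes;
\item no element of $K[V,V_a]$ that is nonzero on $Z(a)$ vanishes.
\end{itemize}
Given $\epsilon$, let $\Bad(E)$ be the set of free $q\in\cL$ for which more than $\epsilon|\cA|$ members of $\cA$ are not clean for $(q,E)$.
\end{definition}

\begin{theorem}\label{thm:sg}
For all $b,r$ and $0<\epsilon\le1/2$ there are $R,N_0$ and $\eta>0$ such that the following holds. Let $\cA,S\subseteq\cL$ with $N=|\cA|\ge N_0$ and $|S|\le N/\epsilon$, and let $|V|,|V_a|\le r$. Then there is a subspace $\cU\supseteq U(y)+U(V)$ such that:
\begin{enumerate}
\item[(i)] The absorbed primes of $\cL$ have transcendence degree at most $R$.
\item[(ii)] If $q\in\cL$ is free and $\Xi\subset\Gamma_q$ has at most $B$ points, then $\Gamma_a$ meets $\Gamma_q\setminus\Xi$ for all but $\epsilon N$ of the $a\in\cA$.
\item[(iii)] Every set $E\subseteq\cL$ of free primes with $|E\setminus S|\le\eta N$ satisfies $|\Bad(E)|\le\min\{|E|/4,\eta N\}$.
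\end{enumerate}
\end{theorem}

The proof uses two lemmas. For $p\in X\cap\Lambda$, let $Y_p$ be the smallest variety defined over $K$ that contains $p$, and put
\[
N_p=\spn\{\nabla\varphi(p):\varphi\in K[x],\ \varphi(p)=0\}.
\]
Since $\Lambda$ misses every $K$-variety of codimension more than $|y|+2$, the codimension of $Y_p$ in $X$ is at most $2$, and $\dim N_p\le b+2$. The first lemma adapts Seidenberg's argument that derivations preserve minimal primes \cite{Sei67}.

\begin{lemma}\label{lem:normal}
Let $g_1,\dots,g_t\in K[x]$. If $Y_p$ is an irreducible component of their common zero set in $X$, then $N_p\subseteq U(y)+\sum_iU(g_i)$. In particular, if $p\in\Gamma_a$, and $g\in K[x]$ vanishes at $p$ but not on all of $Z(a)$, then
\begin{equation}\label{eq:normal}
N_p\subseteq U(y)+U(a)+U(g).
\end{equation}
\end{lemma}

\begin{proof}
Let $O$ be the localization of $K[x]$ at the ideal of $Y_p$, and $O'$ the local ring of $\Lambda$ at $p$. The map $K[x]\to\CC[\Lambda]$ is a polynomial extension, followed by a localization and an extension of scalars. Thus $O\to O'$ is flat and local, hence faithfully flat.

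Let $I=\langle y-c,g_1,\dots,g_t\rangle\subset O$, and let $v\in\CC^n$ annihilate $U(y)+\sum U(g_i)$. The derivative $\partial_v$ of each generator of $I$ vanishes on the reduced surface $X\cap\Lambda$, so it lies in $IO'$. By the Leibniz rule, $\partial_v$ maps $I$ into $IO'$.

Take $\varphi\in K[x]$ with $\varphi(p)=0$. As $Y_p$ is a component, there is a least $e\ge1$ with $\varphi^e\in I$. Then $e\varphi^{e-1}\partial_v\varphi\in IO'$. If $\partial_v\varphi(p)\neq0$, this gives $\varphi^{e-1}\in IO'\cap O=I$, a contradiction. So $v$ annihilates $N_p$.
\end{proof}

The second lemma is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:scaling}
For all $\beta$ and $\tau>0$ there is $\Delta$ with the following property. Let $(U_z)$ be a finite family of subspaces, each of dimension at most $\beta$, of a finite dimensional complex space, and fix a probability distribution on the indices. Then there are a subspace $U$ of dimension at most $\Delta$ and a symmetric relation ``close'' on the indices such that:
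\begin{itemize}
\item two independent random indices are close with probability at most $\tau$;
\item any three indices whose spaces are not in direct sum modulo $U$ contain a close pair.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sg}]
Put $\eta=\epsilon/(10B)$, $\theta=\eta\epsilon/2$ and $\tau=(\theta\epsilon^2/(256B))^2$. Let $\Delta$ be a large enough constant, depending only on $b,\delta,\tau$. For $z\in\cL$ and the current $\cU$, let $U^+(z)$ be the sum of $U(z)$, of $U(V_z)$ if $z\in\cA$, and, if $z$ is free, of the spaces $N_p$ at its critical points. A space $\cU'\supseteq\cU$ \emph{touches} $z$ if $U^+(z)\cap\cU'\not\subseteq\cU$. If it does not, then
\begin{equation}\label{eq:untouched}
\cU'\cap(\cU+U^+(z))=\cU.
\end{equation}

Start with $\cU=U(y)+U(V)$. While some $\cU'\supseteq\cU$ with $\dim\cU'/\cU\le\Delta$ touches more than $\eta N$ members of $\cA\cup S$, replace $\cU$ by $\cU'$. Critical points stay critical, and a free prime has at most $B$ of them. So all the values that $U^+(z)$ takes during the process lie in one space of bounded dimension. Each touch enlarges the intersection of that space with $\cU$, so each $z$ is touched boundedly often. Hence the process ends after boundedly many steps, and $\dim\cU$ is bounded. From now on, every extension of $\cU$ by at most $\Delta$ dimensions touches at most $\eta N$ members of $\cA\cup S$.

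To prove (i), let $q$ be absorbed and let $v$ annihilate $\cU$. Then $\partial_vq$ has degree less than $\deg q$ and vanishes on $\Gamma_q$, a curve of degree $\deg q\cdot\deg X$. By B\'ezout's theorem it vanishes on $X\cap\Lambda$. Thus
\begin{equation}\label{eq:absorbed}
U(q)\subseteq\cU\quad\text{for every absorbed }q.
\end{equation}
The Jacobian criterion, at a point of $X\cap\Lambda$ with $Y_p=X$, bounds the transcendence degree by $\dim\cU$.

For free $q$ put $\cU_q=\cU+U(q)$, and note that $\cU_q$ touches $q$. The next claim gives (ii).

\begin{claim}\label{cla:meet}
Let $q$ be free and let $\Xi\subset\Gamma_q$ have at most $B$ points. For all but $3\eta N$ of the $a\in\cA$, the space $\cU_q$ does not touch $a$ and $\Gamma_a$ meets $\Gamma_q\setminus\Xi$.
\end{claim}

\begin{proof}
Let $\cA'$ consist of the $a\in\cA$ that are not touched by $\cU_q$ and have $\Gamma_a\cap\Gamma_q\subseteq\Xi$. On the smooth projective model of $\Gamma_q$, the divisor of such an $a$ has bounded multiplicities and is supported on the boundedly many places over $\Xi$ and at infinity. So at most $M$ divisors occur, with $M$ depending only on $b,\delta$. Choose a representative $a_i\in\cA'$ for each, and put $\cU'=\cU_q+\sum U(a_i)$.

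Suppose that $a\in\cA'$ is not a representative and is not touched by $\cU'$. For some $i$, the ratio $a/a_i$ is constant on $\Gamma_q$. Since $\Lambda$ is generic, it is a constant $\lambda\in K$ on $Z(q)$. So $Z(q)$ is a component of the zero set of $a-\lambda a_i\ne0$. At the infinitely many $p\in\Gamma_q$ with $Y_p=Z(q)$, Lemma~\ref{lem:normal} gives $\nabla q(p)\in\cU+U(a_i)+U(a)$. By \eqref{eq:untouched} for $\cU'$ and $a$, we get $\nabla q(p)\in\cU+U(a_i)$. By \eqref{eq:untouched} for $\cU_q$ and $a_i$, we get $\nabla q(p)\in\cU$. This is impossible, as $q$ is free.

Hence $|\cA'|\le M+\eta N\le2\eta N$ if $N_0\ge M/\eta$. At most $\eta N$ further primes are touched by $\cU_q$.
\end{proof}

Now let $E$ be as in (iii). The next claim is the uniqueness step.

\begin{claim}\label{cla:third}
If $q\in\Bad(E)$, then for more than $\epsilon N/2$ primes $a\in\cA\setminus\{q\}$ there are $s\in E\setminus\{q,a\}$ and $p\in\Gamma_q\cap\Gamma_a\cap\Gamma_s$ with $\nabla a(p)\notin\cU$.
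\end{claim}

\begin{proof}
Apply Claim~\ref{cla:meet} with $\Xi$ the set of critical points of $q$, and discard the exceptions. Let $a$ remain, and let $p\in\Gamma_q\cap\Gamma_a$ be noncritical for $q$. By \eqref{eq:untouched}, $\nabla q(p)\notin\cU+U^+(a)$, so $N_p\not\subseteq\cU+U^+(a)$. By \eqref{eq:normal} and \eqref{eq:absorbed}, no absorbed prime other than $a$ vanishes at $p$. Neither does an element of $K[V,V_a]$ that is nonzero on $Z(a)$. Moreover, if $a$ is free then $p$ is not critical for $a$, by the definition of $U^+(a)$.

Thus $a$ can fail to be clean only if some $s\in E\setminus\{q,a\}$ vanishes at such a point $p$. We bound the number of absorbed $a$ for which this happens. For these, \eqref{eq:normal} gives $N_p\subseteq\cU_q$. If $p$ is critical for $s$, then $\nabla q(p)\in U^+(s)\cap\cU_q$. Otherwise $\nabla s(p)\in U^+(s)\cap\cU_q$. In both cases the vector is outside $\cU$, so $\cU_q$ touches $s$. There are at most $2\eta N$ such $s\in E$. Each meets $\Gamma_q$ in at most $B$ points, and by the previous paragraph $p$ determines the absorbed prime $a$. So there are at most $2B\eta N$ such $a$. The claim follows since $(3+2B)\eta\le\epsilon/2$.
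\end{proof}

As $|E|\le2N/\epsilon$, it suffices to prove $|\Bad(E)|\le\theta|E|$. Suppose that this fails. Then $E\ne\emptyset$ by Claim~\ref{cla:third}, and we can choose $Q\subseteq\Bad(E)$ with $\theta|E|<|Q|\le|E|$. Put $F=Q\cup E$, so that $|F|\le2|E|\le4N/\epsilon$.

Apply Lemma~\ref{lem:scaling} in $\CC^n/\cU$ to the spaces $U(z)$, indexed by the disjoint union of $\cA$ and $F$, with weights $1/(2N)$ and $1/(2|F|)$. We obtain an extension $\cU'$ of $\cU$ by at most $\Delta$ dimensions. There are at most $4\tau N|F|$ close pairs in $\cA\times F$, and at most $4\tau|F|^2$ in $F\times F$.

Let $\cA_p$ and $F_p$ be the members of $\cA$ and $F$ that vanish at $p$. We count the triples $(q,a,p)$ with
\[
a\in\cA_p,\qquad \nabla a(p)\notin\cU',\qquad q\in F_p\setminus\{a\},\qquad |F_p\setminus\{a\}|\ge2.
\]
The space $\cU'$ touches at most $\eta N$ members of $\cA$. So Claim~\ref{cla:third} gives at least $|Q|\epsilon N/4>\theta\epsilon N|F|/8$ triples.

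For an upper bound, fix $(a,p)$ and put $F'=F_p\setminus\{a\}$. For distinct $z,z'\in F'$, \eqref{eq:normal} gives $\nabla a(p)\in\cU+U(z)+U(z')$. Hence $a,z,z'$ contain a close pair.

The pairs $(a,p)$ for which at least half of $F'$ is close to $a$ contribute at most $2B\cdot4\tau N|F|$ triples. For every other pair, more than half of $F'$ is pairwise close, so $F_p$ contains at least $|F_p|^2/8$ close ordered pairs of distinct primes. Summing over the points of such pairs, of which there are at most $B|F|^2$, we get
\[
\sum_p|F_p|^2\le32B\tau|F|^2,\qquad
\sum_p|\cA_p|^2\le\sum_p\bigl(2|\cA_p|(|\cA_p|-1)+1\bigr)\le 2BN^2+B|F|^2\le\frac{18BN^2}{\epsilon^2}.
\]
By Cauchy--Schwarz these pairs contribute at most $24B\sqrt\tau N|F|/\epsilon$ triples. The total is at most $32B\sqrt\tau N|F|/\epsilon=\theta\epsilon N|F|/8$, a contradiction.
\end{proof}

\section{Uniqueness of decompositions}

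We first show that few restrictions bring two far gates close together.

\begin{claim}\label{cla:collapse}
For all $b,r$ and $0<\epsilon\le1/2$ there is $R$ such that the following holds on every $b$-fiber. Let $V$ be closed with $|V|\le r$. Let $u=h\prod_{q\in S}q^{e_q}$, where $h\in\CC(V)^\times$, $S$ is a set of small primes, and the integers $e_q$ are nonzero. If $\rank(u)>R$, then at most $\epsilon|S|$ small primes $a$ satisfy $\rank(u|_a)\le r$.
\end{claim}

\begin{proof}
Otherwise let $\cA$ be a finite set of $N>\epsilon|S|$ such primes, with $u|_a\in\CC(V_a)$ and $|V_a|\le r$. Since $|S|\ge\rank(u)-r$, we may assume that $N\ge N_0$. Take $K$ so large that $u|_a/h|_a\in K(V,V_a)$ for all $a\in\cA$. Apply Theorem~\ref{thm:sg} with $\cL=\cA\cup S$, and let $E$ be the set of free primes in $S$.

If $E\ne\emptyset$, then (iii) gives a prime $q\in E\setminus\Bad(E)$. Take $a$ that is clean for $(q,E)$, and $p\in\Gamma_q\cap\Gamma_a$ that is noncritical for $q$. On $Z(a)$ we have $\prod_{s\in S\setminus\{a\}}s^{e_s}=P/P'$ with nonzero $P,P'\in K[V,V_a]$. Among $P$, $P'$ and these primes $s$, only $q$ vanishes at $p$. Clearing denominators gives a contradiction.

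So all of $S$ is absorbed, and $\rank(u)$ is bounded by (i).
\end{proof}

Next we need a rank bound for identities. In polynomial rings such bounds were proved for $\delta=1$ \cite{KSar09,SS13}, for $k=3$ \cite{GOS25} and for $\delta=2$ \cite{GOSSS26}. Our recursion needs one for generalized gates on $b$-fibers, so we derive it here.

\begin{claim}\label{cla:nonzero}
For all $k,b,\rho$ there is $R$ such that on a $b$-fiber every nonempty sum of at most $k$ pairwise $R$-far $\rho$-gates is nonzero.
\end{claim}

\begin{proof}
We use induction on $k$, for all $b$ and $\rho$. The case $k=1$ is trivial. Let $C_1+\dots+C_k=0$, and take a bounded closed $V$ with all the arguments in $\CC[V]$. Let $S$ be the set of primes outside $\CC[V]$ whose order is not the same in all the $C_i$. These primes are small, and $S\ne\emptyset$ if $R\ge|V|$.

Fix a constant $r$. If $R$ is large, then Claim~\ref{cla:collapse} with $\epsilon=1/k^2$ gives $a\in S$ with $\rank((C_i/C_l)|_a)>r$ for all $i\ne l$. Let $I\subsetneq[k]$ be the set of indices minimizing $\ord_aC_i$. Then $\sum_{i\in I}C_i|_a=0$. If $r$ is large, Claim~\ref{cla:chart} shows that this contradicts the induction hypothesis on a general fiber of a chart.
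\end{proof}

\begin{claim}\label{cla:unique}
For all $k,b,\rho$ there is $R$ such that the following holds on every $b$-fiber. Suppose that $C_1+\dots+C_j=C'_1+\dots+C'_{j'}$, where all summands are $\rho$-gates, $j'\le j\le k$, and the $C_i$ are pairwise $R$-far. Then $j'=j$ and the two lists agree up to order.
\end{claim}

\begin{proof}
Place the gates $C_i$ and $-C'_i$ in singleton blocks. As long as some blocks have nonzero sums, these sums add up to zero. By Claim~\ref{cla:nonzero}, two of them have a ratio of bounded rank, and we merge their blocks using Claim~\ref{cla:merge}. After at most $2k$ steps every block has sum zero. Ratios within a block then have rank bounded independently of $R$.

For large $R$, each block contains at most one $C_i$. A block containing one also contains some $-C'_l$, and since $j'\le j$ it contains exactly one.
\end{proof}

\section{Reconstruction in constant dimension}\label{sec:const}

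In this section $n$ is constant, and ``procedure'' has the meaning of Section~\ref{sec:param}.

\begin{theorem}\label{thm:rec}
For all $k,b,\rho$ there is $\rho'$, independent of $n$, and a procedure $\Rec(k,b,\rho)$ whose input is a $b$-fiber $X$, an integer $d$ and $f\in\CC[X]$ of degree at most $d$, such that:
\begin{itemize}
\item every accepting run outputs at most $k$ $\rho'$-gates whose sum is $f$;
\item if $f$ is a sum of at most $k$ $\rho$-gates of degree at most $d$, then some run accepts.
\end{itemize}
\end{theorem}

The proof is by induction on $k$. In the main case, $k\ge2$ and $f=C_1+\dots+C_k$, where the $C_i$ are $\rho$-gates of degree at most $d$ that are pairwise $R$-far for a large constant $R$. We set up notation for this case.

Fix a bounded closed $V_0$ with all the arguments in $\CC[V_0]$. For a small prime $a$, put $e_i(a)=\ord_aC_i$ and let $I(a)$ be the set of indices minimizing $e_i(a)$. Let $S$ be the set of small primes with $I(a)\ne[k]$.

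Take $\rho_1$ from Claim~\ref{cla:chart}, and let $\rho_2\ge\rho_1$ bound the number of arguments in the outputs of $\Rec(j,b^+,\rho_1)$ for $j<k$. Take $R_1$ from Claim~\ref{cla:unique} for $(k,b^+,\rho_2)$, and then $r_1$ from Claim~\ref{cla:chart} for $R_1$. Call $a$ \emph{faithful} if $\rank((C_i/C_l)|_a)>r_1$ for all $i\ne l$. None of these constants depends on $R$.

In Section~\ref{sec:data} we recover the restricted gates.

\begin{claim}\label{cla:data}
A uniform operation assigns to each small prime $a$ a set $\Data(a)$ of at most $k$ nonzero elements of $\CC[Z(a)]$. In the main case, for faithful $a$, this set is $\{C_i|_a:i\in I(a)\}$ if $a\in S$, and is empty otherwise.
\end{claim}

In Section~\ref{sec:vote} we glue them.

\begin{claim}\label{cla:vote}
For every $r$ there are $r'$, $R$ and a procedure that outputs products of small primes, such that the following holds in the main case. Let $V$ be closed, with $|V|\le r$ and $\CC[V_0]\subseteq\CC[V]$. Then there are $i\in[k]$ and a closed $W$, with $|W|\le r'$ and $\CC[V]\subseteq\CC[W]$, such that:
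\begin{enumerate}
\item[(a)] some run outputs $G$ with $C_i\in G\cdot\CC[W]$;
\item[(b)] some faithful $a\in S\setminus\CC[V]$ has $i\in I(a)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
For $k=0$, accept if $f=0$. For $k\ge1$, guess one of two branches. The first calls $\Rec(k-1,b,\rho^+)$ on $f$, for a constant $\rho^+\ge\rho$. The second produces a gate $C$ of degree at most $d$ with boundedly many arguments, calls $\Rec(k-1,b,\rho)$ on $f-C$, and adds $C$ to the output. Every accepting run is then correct.

Once $R$ is fixed, Claim~\ref{cla:merge} provides $\rho^+$ for which the first branch covers all sums of fewer than $k$ gates, and all sums in which two gates are not $R$-far. It remains to produce one of the true gates in the other cases.

If $k=1$, guess a bounded closed $W$ with the arguments in $\CC[W]$. Let $G$ be the product of the small prime factors of $f$ outside $\CC[W]$, with multiplicities. Solve the linear system $f=G\cdot H(W)$ for $H$ of degree at most $d$.

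In the main case, apply Claim~\ref{cla:vote} $k+1$ times, starting from $V_0$. The application to $V_t$ gives an index $i_t$ and a tuple $V_{t+1}=W$. Take $R$ large enough for all these applications. There are $s<t$ with $i_s=i_t=i$. By (a) for $V_s$, some run finds $G$ with $C_i=Gh$, where $h\in\CC[W]$ and $W=V_{s+1}$. By (b) for $V_t$, there is $a\notin\CC[W]$ with $C_i|_a\in\Data(a)$.

The procedure guesses $s$, $W$, $a$ and $g\in\Data(a)$. It solves $G|_a\cdot H(W)=g$ on $Z(a)$ for $H$ of degree at most $d$, sets $C=G\cdot H(W)$, and tests that $\deg C\le d$. For the right guesses a solution exists, by Claim~\ref{cla:closed}. By the same claim, $a$ divides no nonzero element of $\CC[W]$. So every solution has $H(W)=h$, and $C=C_i$.
\end{proof}

\subsection{Proof of Claim~\ref{cla:data}}\label{sec:data}

Treat $a$, a chart $y'$ for $a$, and a fiber of $y'$ in $Z(a)$ as parameters. Run $\Rec(j,b^+,\rho_1)$, for each $j<k$, on the restriction of $f|_a$ to that fiber. On each fiber keep only the least $j$ that has an accepting run, if there is one.

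Let $\Omega_{a,y'}$ be the closure of the set of pairs $(x,z)\in Z(a)\times\CC$ such that $z$ is the value at $x$ of a gate output by a kept run on the fiber through $x$. Put $\Omega_a=\bigcap_{y'}\Omega_{a,y'}$. Partition $\Omega_a$ into irreducible pieces, and select those that are dense in the graph of a nonzero $g\in\CC[Z(a)]$ of degree at most $d$. These $g$ form $\Data(a)$, unless there are more than $k$ of them, in which case $\Data(a)=\emptyset$. Every step is uniform by Lemma~\ref{lem:uniform}.

Let $a$ be faithful and $y'$ any chart. On a general fiber, the $C_i|_a$ are pairwise $R_1$-far $\rho_1$-gates of degree at most $d$. By Claim~\ref{cla:unique} their sum over $I(a)$ is nonzero, so $f|_a=\sum_{i\in I(a)}C_i|_a$. By the same claim, on a general fiber no $j<|I(a)|$ has an accepting run. If $|I(a)|<k$, then $j=|I(a)|$ has one, and every such run outputs exactly these gates.

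Hence, for $a\in S$, the set $\Omega_a$ contains the graphs of the $C_i|_a$ with $i\in I(a)$, and the rest of it lies over a proper closed subset of $Z(a)$. Exactly one piece is dense in each graph. For $a\notin S$, all of $\Omega_a$ lies over a proper closed subset. \qed

\subsection{Proof of Claim~\ref{cla:vote}}\label{sec:vote}

\paragraph{The procedure:}
Guess $V$. Let $\cP$ be the set of pairs $(a,g)$ with $a\notin\CC[V]$ and $g\in\Data(a)$, and reject if it is infinite. Let $Y$ be the union, over these pairs, of the zero sets of $g$ in $Z(a)$. All components of $Y$ have codimension $2$ in $X$.

Let $\cL_0$ consist of the small primes $q$ that divide $f$, or occur in a pair, or vanish on components of $Y$ of total degree more than $B$. This set is finite, because by B\'ezout's theorem two primes cannot both vanish on the same such components.

Guess $\Lambda$ and $\cU$ as in Section~\ref{sec:sg}, and let $\cL^\circ$ be the set of free primes in $\cL_0$. For $p\in\Gamma_a$ put $\mu_p(g)=\dim\mathcal O_{\Gamma_a,p}/\langle g\rangle$. This multiplicity is additive on products. Given $D:\cL^\circ\to\{0,\dots,d\}$, we say that $(a,g)$ \emph{votes $e$ at} $q\in\cL^\circ\setminus\{a\}$ if $\Gamma_q\cap\Gamma_a$ contains a point that is noncritical for $q$, and at every such point $p$
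\begin{equation}\label{eq:vote}
\mu_p(g)=e\cdot\mu_p(q)+\sum_{s\in\cL^\circ\setminus\{q,a\}}D(s)\,\mu_p(s).
\end{equation}
We reject if one of these intersections or multiplicities is infinite. Then we run at most $k$ of the following stages.

\begin{enumerate}
\item Set $D(q)=\ord_qf$ for all $q\in\cL^\circ$.
\item Repeat $kd$ times: simultaneously replace each $D(q)$ by the value in $\{0,\dots,d\}$ for which more than half of $\cP$ votes at $q$, or by $0$ if there is none.
\item Either output $G=\prod_{q\in\cL^\circ}q^{D(q)}$, or guess $q$ and $e$, keep in $\cP$ only the pairs that vote $e$ at $q$, and start a new stage.
\end{enumerate}

Finite multiplicities are polynomially bounded and are found by linear algebra. Step 2 is an instance of Lemma~\ref{lem:uniform}(5), on tuples $(q,(a,g),p,s)$. So this is a procedure.

\paragraph{The right guesses:}
Put $\epsilon=(20k)^{-k-1}$ and $m=|S\setminus\CC[V]|$, so that $R-r\le m\le kd$. For large $R$, Claim~\ref{cla:collapse} shows that at most $\epsilon m/2$ primes are unfaithful. Let $\cA$ be the set of faithful primes in $S\setminus\CC[V]$, and put $N=|\cA|\ge m/2$. Let $S'$ be the union of $\cA$ and the unfaithful primes. Then $S\setminus\CC[V]\subseteq S'$ and $|S'|\le2N$.

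By Claim~\ref{cla:data}, each pair with $a\in\cA$ is $(a,C_i|_a)$ for a unique $i\in I(a)$, which we call its \emph{color}. There are at least $N$ colored pairs, and at most $k\epsilon N$ others.

Let $\cL$ consist of $\cL_0$, $S'$ and the small prime factors of the $C_i$. Apply Theorem~\ref{thm:sg} to $\cL,\cA,S'$ and $V$, with all $V_a$ empty, and guess the resulting $\Lambda$ and $\cU$. Primes in $\CC[V]$ are absorbed. By (i), there is a closed $W$ of bounded length $r'$ such that $\CC[W]$ contains $V$ and all absorbed primes of $\cL$. We take $R>r'$.

\paragraph{Analysis of a stage:}
We maintain that in stage $t=0,\dots,k-1$ we have $|\cP|\ge N/(20k)^t$, and that at least $t$ colors have at most $\epsilon N$ pairs each. In particular, $\epsilon N\le|\cP|/(20k)^2$. Let $J$ be the set of colors with at least $|\cP|/(10k)$ pairs. Then $1\le|J|\le k-t$, and each color in $J$ has more than $\epsilon N$ pairs.

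We first check that for $i\in J$, every free small prime factor $q$ of $C_i$ lies in $\cL^\circ$. If not, the components of $Y$ inside $Z(q)$ meet $\Lambda$ in a set $\Xi$ of at most $B$ points. For each pair $(a,C_i|_a)$ we have $a\neq q$, and every component of $Z(a)\cap Z(q)$ is a component of $Y$. So $\Gamma_a\cap\Gamma_q\subseteq\Xi$ for more than $\epsilon N$ primes $a$, contradicting (ii).

For the current $D$ define
\[
E=\{q\in\cL^\circ: D(q)\ne e_i(q)\text{ for some }i\in J\},\qquad
S_J=\{q\in\cL^\circ: e_i(q)\ne e_l(q)\text{ for some }i,l\in J\}.
\]
Then $S_J\subseteq S'$. Initially also $E\subseteq S'$, since a faithful $q\notin S$ has $\ord_qf=e_i(q)$ for all $i$.

Suppose that $(a,g)$ has color $i\in J$ and that $a$ is clean for $(q,E)$. Then $(a,g)$ votes $e_i(q)$ at $q$. Indeed, $g$ is the product of $\prod_{s\in\cL^\circ\setminus\{a\}}s^{e_i(s)}$, of absorbed primes other than $a$, and of an element of $K[V]$ that is nonzero on $Z(a)$. At a point $p$ as in \eqref{eq:vote}, the last two kinds of factors do not vanish. Neither does any $s\ne q,a$ with $D(s)\ne e_i(s)$.

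Let $q\in\cL^\circ\setminus(S_J\cup\Bad(E))$. At most $|\cP|/10+2k\epsilon N<|\cP|/2$ pairs fail to vote at $q$ for the common value of the $e_i(q)$, $i\in J$. So the next error set $E'$ is contained in $S_J\cup\Bad(E)$. By (iii) and induction,
\[
|E'\setminus S'|\le\eta N\qquad\text{and}\qquad|E'|\le|S_J|+|E|/4.
\]
Initially $|E|\le2kd$, so after $kd$ rounds $|E|<\frac43|S_J|+1$.

If $J=\{i\}$, then $S_J=E=\emptyset$ and the output $G$ satisfies (a). Any pair of color $i$ gives (b).

If $|J|\ge2$, then $S_J\ne\emptyset$, since otherwise the ratio of two gates would lie in $\CC(W)$. Hence $|\Bad(E)|\le|E|/4<|S_J|$. Choose $q\in S_J\setminus\Bad(E)$ and $i,l\in J$ with $e_i(q)\ne e_l(q)$, and keep the pairs that vote $e_i(q)$ at $q$. At least $|\cP|/(10k)-\epsilon N\ge|\cP|/(20k)$ pairs of color $i$ remain, and at most $\epsilon N$ of color $l$. So the invariant holds in the next stage, and $|J|=1$ by stage $k-1$. \qed

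\section{Reconstruction in any number of variables}

We now return to $\CC^n$ with $n$ arbitrary. Let $n_0$ be a large constant; after adding dummy variables, $n\ge n_0$. Apply a random invertible linear change of variables with integer entries of polynomial length. Write $x=(x',x'')$, where $x'$ consists of $n_0$ variables. The algorithms in the next two claims take polynomial time and succeed with high probability over this choice.

\begin{claim}\label{cla:oracle}
For all $j,\rho$ there is $R(j,\rho)$ such that the following holds for large $n_0$. If $f$ is a sum of $j$ pairwise $R(j,\rho)$-far $\rho$-gates $C_i\in\QQ[x]$ of degree at most $d$, then a black box for $f$ gives black boxes for all the $C_i$.
\end{claim}

\begin{claim}\label{cla:decompose}
Let $h\in\QQ[x]$ have degree at most $d$ and lie in $\CC[W]$, for an unknown regular tuple $W$ of constant length $r\le n_0$. From a black box for $h$ one can compute small $v_1,\dots,v_r$ and $H$ of degree at most $d$, over a number field of polynomial degree, with $h=H(v_1,\dots,v_r)$.
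\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the analysis, start from the nonzero $T_i$, which are $0$-gates. While we have $j$ $\rho$-gates of which two are not $R(j,\rho)$-far, merge these two by Claim~\ref{cla:merge}, dropping a zero sum. We end with gates $C_1,\dots,C_j$ as in Claim~\ref{cla:oracle}, where $(j,\rho)$ belongs to a finite list depending only on $k,\delta$. Each $C_i$ is a sum of original gates $T_l$, and $\rank(C_i/T_l)$ is bounded for each of them.

The algorithm tries every pair on the list, beginning with $(k,0)$. It obtains black boxes for the $C_i$ and factors them over $\QQ$. The randomized polynomial-time algorithm of \cite{KT90} returns black boxes, degrees and multiplicities for the irreducible factors. We interpolate the factors of degree at most $\delta$, let $G_i$ be their product with multiplicities, and put $h_i=C_i/G_i$.

Take a bounded regular $W$ with $C_i/T_l\in\CC(W)$. A prime factor of $C_i$ outside $\CC[W]$ divides $T_l$, so it divides a rational polynomial of degree at most $\delta$, and hence it does not divide $h_i$. Thus $h_i\in\CC[W]$, and Claim~\ref{cla:decompose} applies; we try all bounded lengths. If $\delta=1$, we can instead find rational linear forms on which $h_i$ depends from its gradients at random points, and interpolate.

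Each trial is stopped at its time bound, and its output is compared with $f$ at a random point. We return the first output that passes, after undoing the change of variables.

Finally, if $\rank(T_i/T_l)\le R(k,0)$, then the irreducible factors of $T_iT_l/\gcd(T_i,T_l)^2$ are small elements of $\CC[W]$ for a bounded regular $W$. By Claim~\ref{cla:closed} they span a space of bounded dimension. So, under the hypothesis of the ``furthermore'' part, no merging takes place. The first trial then finds the $T_i$, and each $h_i$ is a constant.
\end{proof}

\subsection{Proof of Claim~\ref{cla:oracle}}

Let $\rho'\ge\rho$ be the constant of Theorem~\ref{thm:rec} for $(j,0,\rho)$, and $R_1$ that of Claim~\ref{cla:unique} for $(j,0,\rho')$. Neither depends on $n_0$. Take a bounded regular $V$ with all the arguments in $\CC[V]$, and write $C_i/C_l=h\prod q^{e_q}$ with $h\in\CC(V)$, small primes $q$ and $e_q\neq0$. For any constant $t$, if $R(j,\rho)$ is large then $t$ of these primes are algebraically independent.

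If $n_0\ge t+3$, the following hold with high probability after setting $x''=0$. Each $C_i$ is nonzero, the primes $q$ keep their degrees and are pairwise coprime, and the chosen $t$-tuples are algebraically independent. Indeed, these are polynomially many conditions, each implied by the nonvanishing of a nonzero polynomial of degree $O(d)$ in the change of variables.

For any $\xi\in\QQ^n$, the same properties then hold after the substitution $x\mapsto(x',0)+z\xi$, with $z$ a new variable. Suppose that $C_i/C_l$ has rank at most $R_1$ after this substitution. By coprimality and Claim~\ref{cla:closed}, all its substituted $q$ lie in one $\CC[W]$, with $|W|$ bounded independently of $t$. This is false for large $t$. So the substituted gates are pairwise $R_1$-far for every $\xi$, including $\xi=0$.

To evaluate at $\xi$, interpolate $f((x',0)+z\xi)$ and apply $\Rec(j,0,\rho)$ in $n_0+1$ variables. By Claim~\ref{cla:unique}, all accepting runs output the substituted $C_i$. We order them consistently by their distinct restrictions to $z=0$, and evaluate at $x'=0$, $z=1$. \qed

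\subsection{Proof of Claim~\ref{cla:decompose}}

With high probability $w=W(x',0)$ is a regular sequence of forms, of degrees $d_1,\dots,d_r$. Guess $w$, and solve $H(w)=h(x',0)$ for $H$ of degree at most $d$. For the right guess, $H$ is unique and $H(W)=h$.

Start from $v=w$. For $t=1,\dots,\delta$, and for each monomial $M$ of degree $t$ in $x''$, solve the linear system
\[
\sum_i(\partial_iH)(w)\cdot g_{iM}(x')=\text{the coefficient of $M$ in }h-H(v),\qquad \deg g_{iM}\le d_i-t.
\]
Then add $\sum_M g_{iM}M$ to $v_i$. The solutions need not be unique. We show that for any choice of them, after step $t$ there is $\tilde v$ with $H(\tilde v)=h$, $\deg\tilde v_i\le d_i$ and $\tilde v\equiv v \pmod{\langle x''\rangle^{t+1}}$. For $t=\delta$ this gives $v=\tilde v$.

For $t=0$ take $\tilde v=W$. Given $\tilde v$ for $t-1$, its coefficients solve the systems of step $t$. Our solutions differ from them by polynomials $s_{iM}(x')$ with $\sum_i(\partial_iH)(w)s_{iM}=0$ and $\deg s_{iM}\le d_i-t$. Expand $s_{iM}=\sum_l s_{iMl}(w)m_l$ in a homogeneous basis of $\CC[x']$ over $\CC[w]$. Introduce variables $z_i$ of weight $d_i$, give $x$ weight $1$, and put
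\[
\Theta=\sum_{i,M,l}M\,m_l(x')\,s_{iMl}(z)\,\frac{\partial}{\partial z_i}.
\]
By freeness, $\Theta H=0$. The derivation $\Theta$ lowers the weight in $z$ and does not raise the total weight. So $\exp\Theta$ is a polynomial automorphism over $\CC[x]$ that fixes $H$. Replace $\tilde v_i$ by $(\exp\Theta)(z_i)$ evaluated at $z=\tilde v$. The new tuple still satisfies $H(\tilde v)=h$ and the degree bounds. Modulo $\langle x''\rangle^{t+1}$, its $i$-th entry has changed by $\sum_M s_{iM}M$, as required.

To exclude wrong guesses, we test $h=H(v)$ on all coordinate subspaces of dimension at most $2r\delta$. This suffices by the Jacobian argument of \cite{BMS13}. A largest nonzero minor of the Jacobian of $(W,v)$ has degree at most $2r(\delta-1)$. Keep the variables of one of its monomials and the variables indexing its columns. This restriction preserves the transcendence degree of $(W,v)$, so it is injective on $\CC[W,v]$.

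Every step uses only restrictions of $h$ to constantly many variables, which we interpolate. The systems for one value of $t$ form a single linear system of polynomial size. So we have described a procedure in the sense of Section~\ref{sec:param}. We compute its nonempty set of accepting guesses and choose a point of polynomial degree in it. \qed

\begin{thebibliography}{GOSSS26}
\small

\bibitem[AH20]{AH20} T. Ananyan and M. Hochster. Small subalgebras of polynomial rings and Stillman's conjecture. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem[Bar98]{Bar98} F. Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134, 1998.

\bibitem[BDWY13]{BDWY13} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff. Fractional Sylvester--Gallai theorems. \emph{PNAS} 110, 2013.

\bibitem[BMS13]{BMS13} M. Beecken, J. Mittmann and N. Saxena. Algebraic independence and blackbox identity testing. \emph{Inf. Comput.} 222, 2013.

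\bibitem[BSV20]{BSV20} V. Bhargava, S. Saraf and I. Volkovich. Reconstruction of depth-4 multilinear circuits. \emph{SODA}, 2020.

\bibitem[CG84]{CG84} A. L. Chistov and D. Yu. Grigor'ev. Complexity of quantifier elimination in the theory of algebraically closed fields. \emph{MFCS}, 1984.

\bibitem[Chi86]{Chi86} A. L. Chistov. Algorithm of polynomial complexity for factoring polynomials and finding the components of varieties in subexponential time. \emph{J. Soviet Math.} 34, 1986.

\bibitem[Chi17]{Chi17} A. L. Chistov. Systems with parameters, or efficiently solving systems of polynomial equations: 33 years later. I. \emph{Zap. Nauchn. Sem. POMI} 462, 2017.

\bibitem[DGOS18]{DGOS18} Z. Dvir, A. Garg, R. Oliveira and J. Solymosi. Rank bounds for design matrices with block entries and geometric applications. \emph{Discrete Analysis}, 2018.

\bibitem[DH16]{DH16} Z. Dvir and G. Hu. Sylvester--Gallai for arrangements of subspaces. \emph{Discrete Comput. Geom.} 56, 2016.

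\bibitem[DSW14]{DSW14} Z. Dvir, S. Saraf and A. Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. \emph{Forum Math. Sigma} 2, 2014.

\bibitem[GKL12]{GKL12} A. Gupta, N. Kayal and S. Lokam. Reconstruction of depth-4 multilinear circuits with top fan-in 2. \emph{STOC}, 2012.

\bibitem[GKS20]{GKS20} A. Garg, N. Kayal and C. Saha. Learning sums of powers of low-degree polynomials in the non-degenerate case. \emph{FOCS}, 2020.

\bibitem[GOS22]{GOS22} A. Garg, R. Oliveira and A. K. Sengupta. Robust radical Sylvester-Gallai theorem for quadratics. \emph{SoCG}, 2022.

\bibitem[GOS25]{GOS25} A. Garg, R. Oliveira and A. K. Sengupta. Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein-Kelly theorem. arXiv:2504.14729, 2025.

\bibitem[GOSSS26]{GOSSS26} A. Garg, R. Oliveira, A. K. Sengupta, N. Shalmon and A. Shpilka. Rank bounds and polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits. \emph{CCC}, 2026.

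\bibitem[Gri86]{Gri86} D. Yu. Grigor'ev. Factorization of polynomials over a finite field and the solution of systems of algebraic equations. \emph{J. Soviet Math.} 34, 1986.

\bibitem[KSa09]{KSar09} N. Kayal and S. Saraf. Blackbox polynomial identity testing for depth 3 circuits. \emph{FOCS}, 2009.

\bibitem[KSh09]{KS09} Z. Karnin and A. Shpilka. Reconstruction of generalized depth-3 arithmetic circuits with bounded top fan-in. \emph{CCC}, 2009.

\bibitem[KST26]{KST26} N. Kaplan, A. Shpilka and Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106, 2026.

\bibitem[KT90]{KT90} E. Kaltofen and B. Trager. Computing with polynomials given by black boxes for their evaluations. \emph{J. Symbolic Comput.} 9, 1990.

\bibitem[OS24]{OS24} R. Oliveira and A. K. Sengupta. Strong algebras and radical Sylvester-Gallai configurations. \emph{STOC}, 2024.

\bibitem[PS22]{PS22} S. Peleg and A. Shpilka. Robust Sylvester-Gallai type theorem for quadratic polynomials. \emph{SoCG}, 2022.

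\bibitem[Rup86]{Rup86} W. Ruppert. Reduzibilit\"at ebener Kurven. \emph{J. Reine Angew. Math.} 369, 1986.

\bibitem[Sei67]{Sei67} A. Seidenberg. Differential ideals in rings of finitely generated type. \emph{Amer. J. Math.} 89, 1967.

\bibitem[SGA2]{SGA2} A. Grothendieck. \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}. North-Holland, 1968.

\bibitem[Shp09]{Shp09} A. Shpilka. Interpolation of depth-3 arithmetic circuits with two multiplication gates. \emph{SIAM J. Comput.} 38, 2009.

\bibitem[Sin16]{Sin16} G. Sinha. Reconstruction of real depth-3 circuits with top fan-in 2. \emph{CCC}, 2016.

\bibitem[SS96]{SS96} M. Sipser and D. Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem[SS13]{SS13} N. Saxena and C. Seshadhri. From Sylvester-Gallai configurations to rank bounds. \emph{J. ACM} 60, 2013.

\bibitem[SS25]{SS25} S. Saraf and D. Shringi. Reconstruction of depth 3 arithmetic circuits with top fan-in 3. \emph{CCC}, 2025.

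\bibitem[SSV25]{SSV25} S. Saraf, D. Shringi and N. Varadarajan. Reconstruction of depth-3 arithmetic circuits with constant top fan-in. ECCC TR25-222, 2025.

\end{thebibliography}

\appendix

\section{Appendix}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
We use the following results, all for a constant number of variables and dense inputs. Quantifier elimination takes polynomial time \cite{CG84}; this is item 1. Factorization, and decomposition into irreducible or absolutely irreducible components, take polynomial time over finitely generated extensions of $\QQ$ of constant transcendence degree \cite{Chi86,Gri86}. Each component comes with equations and with a birational linear projection onto a hypersurface. Finally, a plane curve of given degree in characteristic zero is absolutely irreducible if and only if an explicit matrix of polynomial size, linear in its coefficients, has full rank \cite{Rup86}.

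Let $Z$ be a $\QQ$-irreducible variety of parameters. It suffices to compute the answer over $\QQ(Z)$, together with a proper closed subset of $Z$ outside which the answer specializes correctly. We then recurse on the components of that subset. The depth is at most the number of parameters, and each level increases sizes polynomially.

For item 2, partition the object over the algebraic closure of $\QQ(Z)$ into pieces, each projecting isomorphically onto a nonempty open subset of an irreducible hypersurface $\Phi=0$. Index conjugate pieces by the roots of a polynomial. That these data describe such a partition is a conjunction of polynomially many first-order statements, apart from the irreducibility of $\Phi$. So item 1 finds where they fail. To preserve irreducibility, choose an absolutely irreducible plane section of $\Phi$ of full degree, which by effective Bertini can be found in a grid of polynomial size. Then exclude the zeros of a top-degree coefficient and of a nonzero maximal minor of Ruppert's matrix.

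For item 3, compute over $\QQ(Z)$ and exclude the zeros of the denominators and of the minors that certify ranks. Vanishing on a piece means divisibility by $\Phi$ after substituting the inverse of the projection, which is a linear condition. The closure of an object is cut out by polynomials whose degree is at most the sum of the degrees of its pieces.

For item 4, the product is a norm from a finite reduced $\QQ(Z)$-algebra of polynomial dimension. It specializes wherever the denominators and the discriminant are nonzero.

For item 5, split the tuples into their polynomially many Galois orbits over $\QQ(Z)$. The initial labels are constant on orbits. All tuples in one orbit have their subtuples in the same orbits, and have the same number of extensions in any given orbit. By items 1 and 2, this table is unchanged outside a computable proper closed subset of $Z$. The labels therefore stay constant on orbits, and we run all the updates once, on the table alone.
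\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scaling}]
Take an integer $t\ge12\beta/\tau$. While some subspace of dimension at most $t\beta$ meets $U_z$ nontrivially with probability more than $1/t^2$, pass to the quotient by it. Each step lowers the expected dimension of $U_z$ by more than $1/t^2$. So the total kernel $U$ has dimension at most $\Delta=t^3\beta^2$. From now on $U_z$ denotes the image in the last quotient.

Draw independent indices $z_1,\dots,z_t$, and let $\Omega$ be the event that their spaces are in direct sum. Then $\Pr[\Omega]\ge1-1/t$. Fix a basis of each $U_z$. For a Hermitian inner product $M$, define, using Gram determinants in these bases,
\[
\Psi(M)=\mathbb E\Bigl[\mathbf 1_\Omega\Bigl(\sum_{i}\log\det M|_{U_{z_i}}-\log\det M|_{U_{z_1}\oplus\dots\oplus U_{z_t}}\Bigr)\Bigr].
\]
By Fischer's inequality, $\Psi\ge0$. Let $P_z$ and $P_\oplus$ be the $M$-orthogonal projections onto $U_z$ and onto the direct sum. Along the path $M(e^{sA}\cdot,\cdot)$, with $A$ self-adjoint and $\|A\|\le1$, the derivative of $\Psi$ at $s=0$ is $\tr(AG)$, where
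\[
G=\mathbb E\Bigl[\mathbf 1_\Omega\Bigl(\sum_iP_{z_i}-P_\oplus\Bigr)\Bigr].
\]
By the Cauchy--Binet formula, each determinant along the path is a nonnegative combination of functions $e^{s\lambda}$ with $|\lambda|\le t\beta$. So the second derivative of $\Psi$ is bounded independently of $M$ and $s$. If $\|G\|>1$, we can therefore decrease $\Psi$ by a fixed positive amount. Hence some $M$ has $\|G\|\le1$, and we fix it.

Put $P=\mathbb E[P_{z_1}]$ and $P'=\mathbb E[\mathbf 1_\Omega P_{z_1}]$. By symmetry $\|P'\|\le2/t$. Also $P-P'$ is positive semidefinite, with trace at most $\beta/t$. For independent $z,z'$ we get
\[
\mathbb E[\tr(P_zP_{z'})]=\tr(P^2)\le\|P'\|\tr P+\|P\|\tr(P-P')\le3\beta/t.
\]
Call $z,z'$ close if $\tr(P_zP_{z'})\ge1/4$. By Markov's inequality this has probability at most $\tau$.

Finally, suppose that $u_1+u_2+u_3=0$ for vectors from three of the spaces, where $u_1\ne0$ is the longest. Then $|\langle u_1,u_l\rangle|\ge\|u_1\|^2/2\ge\|u_1\|\|u_l\|/2$ for some $l\in\{2,3\}$. In particular $u_l\ne0$, and the two corresponding indices are close.
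\end{proof}

\end{document}
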